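# Exact Distributed Shortest Paths Have No Universally Optimal Algorithm

Claude

*Autonomous unpublished manuscript*

**Abstract.** The low-congestion shortcut framework aims at distributed algorithms that are, on every network, about as fast as the best algorithm designed for that network. Haeupler and Li began this program for approximate single source shortest paths (SSSP).

We prove that the goal is unattainable for exact SSSP, even within a small polynomial factor. We construct a family of $n$-node undirected networks of diameter $D$ with the following properties in the CONGEST model:

- each network has its own algorithm that solves exact SSSP in $O(D)$ rounds, for every source and all edge weights;
- every single algorithm needs $D\cdot n^{\Omega(1)}$ rounds on some network of the family;
- one algorithm solves part-wise aggregation in $O(D)$ rounds on the whole family.

The lower bound is unconditional and allows randomization and unbounded local computation. It extends to $(1+\epsilon)$-approximations for small $\epsilon$, with a gap of $(1/\epsilon)^{\Omega(1)}$. It also separates CONGEST from supported CONGEST for a standard global optimization problem.

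## 1 Introduction

This paper shows that knowing the topology of a network can make shortest path computations polynomially faster.

Garay, Kutten and Peleg [14] asked for distributed algorithms that are optimal on every network. Haeupler and Li [19] used low-congestion shortcuts [15] to obtain shortest path approximations whose running time adapts to the network. Later work improved the approximation to $1+\epsilon$ [25, 29], and showed that shortcut-based algorithms are optimal on every network, provided that good shortcuts can be constructed quickly [21]. It is natural to hope for an equally adaptive exact algorithm, perhaps governed by another graph parameter. We show that there is none.

Sections 1.1 and 1.2 give the definitions, Section 1.3 states the results, and Section 1.4 discusses earlier work. Section 2 builds the hard instances and Section 3 the networks. Sections 4 and 5 prove the upper and lower bounds.

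### 1.1 Universal Optimality: A Brief Summary

For an algorithm $\mathcal A$ and a network $G$, let $T_{\mathcal A}(G)$ be the least $T$ such that, for every input on $G$, all nodes hold a correct output after $T$ rounds with probability at least $2/3$.

**Definition 1 (following [21]).** An algorithm $\mathcal A$ is **$\alpha$-competitive** if $T_{\mathcal A}(G)\le \alpha(n)\, T_{\mathcal A'}(G)$ for every $n$-node network $G$ and every algorithm $\mathcal A'$ that is correct on all networks. It is **universally optimal** if it is $\mathrm{polylog}(n)$-competitive.

**Definition 2.** In **part-wise aggregation**, the nodes are partitioned into connected parts. Each node knows a value and the name of its part. It must learn the aggregate of the values in its part under a given associative and commutative operation. Values and aggregates have $O(\log n)$ bits.

Part-wise aggregation is the communication task that shortcuts are built to solve.

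### 1.2 CONGEST Model and Shortest Path Problems

A network is a connected undirected graph with $n$ nodes and hop diameter $D$, together with its node identifiers. In each synchronous round, every edge carries one word of $O(\log n)$ bits in each direction. A node initially knows $n$, $D$, its own identifier and those of its neighbors. In **supported CONGEST** [26], it also knows the entire network.

An SSSP input consists of a source and integer edge weights in $[1,n^4]$. Each weight is initially known only to the endpoints of its edge. In the **$(1+\epsilon)$-approximate distance problem**, every node outputs a number between its distance from the source and $1+\epsilon$ times that distance. In the **tree problem**, every node outputs its incident edges in a spanning tree whose distances from the source have this accuracy. The exact problems have $\epsilon=0$.

### 1.3 Our Results

**Theorem 1.** *There are constants $c,C>0$ such that the following holds for all large $n$ and all $\epsilon$ with $n^{-c}\le\epsilon\le(\log n)^{-C}$. There is a family $\mathcal G$ of $n$-node networks, all of the same diameter $D$, such that:*

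*(a) For every $G\in\mathcal G$, some deterministic algorithm computes exact SSSP distances and trees on all networks and takes $O(D)$ rounds on $G$.*

*(b) Every algorithm $\mathcal A$ for $(1+\epsilon)$-approximate SSSP distances or trees has $T_{\mathcal A}(G)\ge D\epsilon^{-c}$ for some $G\in\mathcal G$.*

*(c) One deterministic algorithm solves part-wise aggregation in $O(D)$ rounds on every $G\in\mathcal G$.*

Taking $\epsilon=n^{-c}$ gives two corollaries.

**Corollary 2.** *There is a constant $c'>0$ such that no CONGEST algorithm for exact undirected SSSP is $n^{c'}$-competitive. In particular, none is universally optimal.*

**Corollary 3.** *On some family of networks, exact SSSP takes $O(D)$ rounds in supported CONGEST and $D\cdot n^{\Omega(1)}$ rounds in CONGEST.*

By part (c), the gap does not come from the cost of constructing shortcuts. Our exponent is very small, and we have not optimized it.

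**The idea.** The network contains many gadgets. Each holds an instance whose two halves must interact many times over a slow connection. The network also contains meeting places, where copies of the two halves can interact quickly. Each half can reach only some of the places, and a gadget needs one that both halves reach. An algorithm that knows the network knows such a place. Without that knowledge, one must solve a set intersection problem for every gadget, across a cut that is too small.

Two difficulties arise. First, a half must be unable to send a short summary of itself to an arbitrary place. We therefore split it into pointers and a table, so that the raw data is too large to move and a summary is too expensive to compute. Second, the fast algorithm must handle arbitrary weights on all edges, including those leading to the meeting places. This is possible because shortest paths need less communication than the intersection problems.

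### 1.4 Related Work

The closest work is by Haeupler, Wajc and Zuzic [21]. They formalized universal optimality and achieved it in supported CONGEST for minimum spanning trees and several approximation problems. On unknown networks, shortcuts can be constructed with a polynomial loss in quality and an additional $n^{o(1)}$ factor [20]. Broadcast has a universally optimal algorithm on unknown networks [12]. Work on exact SSSP in general networks, such as [6], gives bounds in terms of $n$ and $D$.

Foerster, Korhonen, Rybicki and Schmid [13] asked how much knowing the network helps, and gave separations for specially made tasks. The question for well-studied problems is recorded as open in [21]. Corollary 3 answers it for SSSP.

Our proof uses several known ideas.

- Lower bounds on interaction for reachability appear in streaming [2, 3, 4, 7, 18]. These results reach at most about $\log n$ passes, which is too few to refute universal optimality, so we build our own instances.
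- Surrounding a block by two blocks that select and check its route resembles the permutation hiding of Chen et al. [7]. We force routes by convexity, as in Hesse's construction [22]. The dependencies between our lookups resemble the graph of Cohen and Pietrzak [8].
- Long paths with thin shortcuts come from Das Sarma et al. [11]. Splitting data into pointers and tables is the index gadget of communication complexity [17].
- Lemma 11 is the density-restoring partition from lifting and presampling [9, 16, 17, 28]. Lemma 14 adapts the information complexity arguments of [5, 23].

## 2 A Layered Graph with Many Dependent Lookups

Fix the constants $q=2^{2000}$, $\rho=20q$ and $R=8\rho$. A **label** is a pair $\lambda=(x,y)$ with $x,y\in\{0,\dots,q-1\}^{400}$. Thus $|x|,|y|\le\rho$ in Euclidean norm. There are $N=q^{800}$ labels, and we add labels coordinatewise modulo $q$. For a large integer $\ell$, put
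$$M=N^\ell,\qquad L=M^{0.51},\qquad P=M^{0.52},\qquad m=M^{0.27}.$$
These are integers, and $2^\ell\le M^{0.001}$.

### 2.1 The Lookup Problem

Consider the following binary tree. The root has height $\ell$. A node $\nu$ of height $h\ge1$ has a first child $\nu'$ of height $\max(h-400,0)$ and a second child $\nu''$ of height $h-1$. Nodes of height $0$ are leaves, so there are at most $2^\ell$ leaves. The **last leaf** of a subtree is reached by always taking the second child.

A **context** of $\nu$ assigns a label to every ancestor whose second subtree contains $\nu$. An **entry** is a pair $e=(\sigma,c)$ of a leaf and a context of that leaf.

An **instance** consists of the following data for each side $X\in\{A,B\}$:

- a **pointer** $\pi^X(e)\in[m]^2$ for every entry $e$;
- a **table** $Y^X$, which holds a label in every **cell** $(e,k,k')$ with $(k,k')\in[m]^2$.

Write $f^X(e)=Y^X(e,\pi^X(e))$. Define values by
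$$\mathrm{val}(\sigma,c)=f^A(\sigma,c)+f^B(\sigma,c),\qquad \mathrm{val}(\nu,c)=\mathrm{val}(\nu'',c\lambda)\quad\text{where }\lambda=\mathrm{val}(\nu',c).$$
Here $c\lambda$ extends $c$ by assigning $\lambda$ to $\nu$. The **answer** is the value of the root in the empty context.

Evaluating the answer visits each leaf once, at an entry we call its **true entry**. For every ancestor $\nu$ whose second subtree contains a leaf $\sigma$, call the last leaf of $\nu'$ a **predecessor** of $\sigma$. The context in the true entry of $\sigma$ is the list of the values of its predecessors.

The next lemma says that evaluation takes many phases, even if up to $0.9\ell$ labels of each context can be guessed.

**Lemma 4.** *There is a constant $z\in(1,2)$ with the following property. Give each leaf a time $\tau(\sigma)\in\{1,2,\dots,\infty\}$, and call a predecessor $\sigma'$ of $\sigma$ late if $\tau(\sigma')\ge\tau(\sigma)$. If every leaf of finite time has at most $0.9\ell$ late predecessors, then the last leaf has time at least $z^{0.05\ell}$.*

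*Proof.* Put $\mu=z^{0.95}$, and choose $z$ so close to $1$ that $(\mu-1)\mu^{399}\le1-1/z$.

Consider a subtree of height $h$ whose last leaf has finite time $\tau^*$. Let $\theta_1,\theta_2,\dots$ be real numbers such that each leaf of the subtree with finite time $\tau$ has at most $\theta_\tau$ late predecessors inside the subtree. We prove by induction that
$$\sum_{\tau\le\tau^*}z^{\theta_\tau}\ge\mu^h.$$
For $h=0$, this holds because $\theta_{\tau^*}\ge0$.

For $h\ge1$, let $\tau_1$ be the time of the last leaf of the first subtree. That leaf is a predecessor of every leaf of the second subtree. Hence the second subtree satisfies the hypothesis with $\theta_\tau$ lowered by one for all $\tau\le\tau_1$.

If $\tau^*\le\tau_1$, the sum is therefore at least $z\mu^{h-1}\ge\mu^h$. Otherwise, split the sum into $S_1$, over $\tau\le\tau_1$, and the remainder $S_2$. By induction, $S_1\ge\mu^{h-400}$ and $S_1/z+S_2\ge\mu^{h-1}$. Thus
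$$S_1+S_2\ge\mu^{h-1}+(1-1/z)\mu^{h-400}\ge\mu^h.$$
Taking $h=\ell$ and $\theta_\tau=0.9\ell$ proves the lemma. ∎

From now on, let $r=\lfloor z^{0.04\ell}\rfloor$. Then $r=M^{\Omega(1)}$ and $r\le M^{0.001}$.

### 2.2 Construction

We encode an instance as a layered graph $H$ with far fewer vertices than there are entries. A single vertex cannot store a context. An edge can, through its position and its direction.

A vertex consists of a layer number, a **point** and a **stack** of labels. A point consists of a **position** in $\mathbb Z^{400}$ and an **energy** in $\mathbb Z$. Some vertices also have an **index** in $[m]$. A step with **velocity** $u$ adds $(u,|u|^2)$ to the point. If a context $c$ assigns $(x_h,y_h)$ to the ancestor of height $h$, its velocity is
$$v(c)=\sum_hR^hx_h.$$

A **block** for a tree node of height $h$ occupies $K_h=6\cdot9^h$ consecutive steps. For every context $c$ it has a **track**, a sequence of points with constant velocity $v(c)$. The track of the root block starts at the origin. The label on top of the stack on entering a block is its **claim**, which the block verifies.

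The edges below are included for all contexts and all stacks. They leave the stack unchanged unless stated otherwise.

**Leaf blocks.** For an entry $e=(\sigma,c)$, all six steps follow the track of $c$. Let $\pi^A(e)=(k_1,k_2)$.

1. Step 1 pushes an arbitrary label $\lambda$ and enters index $k_1$.
2. Step 2 leads from index $k$ to index $k'$ exactly when $Y^A(e,k,k')=\lambda$.
3. Step 3 leads from index $k_2$ to a vertex without an index.

Steps 4–6 do the same with $\pi^B$ and $Y^B$, except that nothing is pushed, the cell is compared with the claim minus $\lambda$, and step 6 pops $\lambda$. The indexed vertices of steps 1–3 belong to side $A$, and those of steps 4–6 to side $B$. Steps 2 and 5 give **table edges**. The other four steps give **pointer edges**.

**Internal blocks.** Let $\nu$ have height $h\ge1$. For every context $c$ with velocity $v=v(c)$ and every label $\lambda=(x,y)$, define a **route** $(c,\lambda)$. It starts where the track of $c$ starts and has nine stages.

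| Stage | Content | Velocity | Stack operation |
|---|---|---|---|
| 1 | rest | $v$ | first step pushes any label |
| 2 | block for $\nu'$ | $v$ | |
| 3 | rest | $v$ | |
| 4 | departure | $v+R^hy$ | last step pops $\lambda$ |
| 5 | block for $\nu''$ | $v+R^hx$ | |
| 6 | return | $v-R^h(x+y)$ | first step pushes $\lambda$ |
| 7 | rest | $v$ | |
| 8 | block for $\nu'$ | $v$ | |
| 9 | rest | $v$ | last step pops |

Stages 4, 5 and 6 have $K_{h-1}$ steps each. Every rest has at least $K_{h-1}$ steps, chosen so that the total is $K_h$. In each step of stage 6, the energy is additionally lowered by the **discount**
$$R^{2h}\left(|x|^2+|y|^2+|x+y|^2\right)\le6\rho^2R^{2h}.$$
The three velocity offsets sum to zero, and the discounts cancel the extra energy. So the route rejoins the track of $c$ at the end of stage 6.

Stages 2 and 8 define the tracks of $c$ in the two blocks for $\nu'$. Stage 5 defines the track of $c\lambda$ in the block for $\nu''$. The edges in these three stages are those of the child blocks. In the other stages, edges join consecutive points of routes. In stages 4 and 6, the edges of route $(c,\lambda)$ are included only with $\lambda$ as the top label.

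We need one separation property:

> **(S)** If distinct contexts $c,c'$ of a block of height $h$ have the same velocity, then in every layer the positions of their tracks differ by a nonzero vector in $K_hR^{h+1}\mathbb Z^{400}$.

Indeed, equal velocities imply equal $x$-vectors, since $q<R$. The positions then differ by $\sum_{j>h}K_{j-1}R^j(y_j-y'_j)$. For the same reason, this sum vanishes only if all $y$-vectors agree.

Finally, add a **start** vertex. Join it to the $N$ vertices at the beginning of the root track whose stack is a single label. The vertex at the end of the root track with stack $(\lambda)$ is the **sink** of $\lambda$. Write $K=K_\ell$.

All velocities have norm at most $R^{\ell+1}$, each step changes the energy by at most $R^{2\ell+2}$, and stacks hold at most $\ell/400+3$ labels. Ignoring indices, the vertices therefore come from a fixed set of size
$$O\big((9R)^{402\ell}N^{\ell/400}\big)=O\big(1440^{402\ell}q^{404\ell}\big)\le q^{408\ell}=L.$$
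So $H$ has at most $L$ unindexed vertices and at most $mL$ indexed vertices on each side.

### 2.3 Correctness

A path is **forward** if every edge advances one layer.

**Lemma 5.** *There is a forward path from the start to the sink of $\lambda$ if and only if $\lambda$ is the answer.*

*Proof.* Following the evaluation and always pushing the correct labels gives a forward path to the sink of the answer.

For the converse, fix a velocity $v$. If a step adds $(u,w)$ to the point and has discount $\xi\ge0$, define its **$v$-excess** as
$$w-2\langle u,v\rangle+|v|^2=|u-v|^2-\xi.$$
The total excess of a forward path depends only on the layers and points of its ends. It is zero between two points of a track of velocity $v$.

For $h\ge1$, put $\Xi_h=\frac3{32}R^{2h+2}K_h$ and $\Delta_h=R^hK_h$. Put $\Xi_0=\Delta_0=0$. The discounts on a path through a block of height $h$ total at most $\Xi_h$. We prove the following statement by induction on $h$. At the root, it gives the lemma.

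> Let $c$ be a context of a block for a node $\nu$ of height $h$. Suppose a forward path crosses the block, enters at a position within $\Delta_h$ of the track of $c$, and has $v(c)$-excess at most $0$ in the block. Then its claim is $\mathrm{val}(\nu,c)$.

Write $v=v(c)$. If $h=0$, there are no discounts. So every step has velocity $v$, and the positions are exactly those of the track. By (S), all six edges belong to the entry $(\nu,c)$. They force the claim to be $f^A(\nu,c)+f^B(\nu,c)$.

Now let $h\ge1$. The velocities $u$ of the path satisfy
$$\sum|u-v|^2\le\Xi_h<R^{2h+2}K_h/9.$$
By Cauchy–Schwarz, its distance from the track's position is always at most $\Delta_h+\sqrt{K_h\Xi_h}<K_hR^{h+1}$.

In a rest, $u-v$ lies in $R^{h+1}\mathbb Z^{400}$. A rest has at least $K_h/9$ steps, so one of them has $u=v$. By (S), this edge belongs to the track of $c$. Thus **the path meets the track of $c$ exactly, including its energy, in each of the four rests**.

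Consider the path between such meeting points in stages 1 and 3. Its total $v$-excess is zero, and a rest step of velocity $v+\delta$ contributes $|\delta|^2$. Hence the excess $E$ in the child block satisfies
$$E+\tfrac14\sum|\delta|^2\le0.\tag{1}$$
In particular $E\le0$. If the child has height $h'$, then also $E\ge-\Xi_{h'}$. Every nonzero $\delta$ has norm at least $R^{h+1}$. So the path enters the child block at a distance from its track of at most
$$\sum|\delta|\le4\Xi_{h'}/R^{h+1}\le\Delta_{h'}.\tag{2}$$
By induction, the label pushed in stage 1 is $\lambda=\mathrm{val}(\nu',c)$. The same argument between stages 7 and 9 shows that the label pushed in stage 6 is also $\lambda$.

Write $\lambda=(x,y)$ and $v'=v+R^hx$. Between the meeting points in stages 3 and 7, compare the path with the route $(c,\lambda)$. They have the same total $v'$-excess, and the route has excess zero in stage 5.

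At each step outside stage 5, the path and the route have the same discount, and their velocities differ by some $\delta\in R^{h+1}\mathbb Z^{400}$. The route's velocity is within $3\rho R^h$ of $v'$. So the path's excess in this step exceeds the route's by at least
$$|\delta|^2-6\rho R^h|\delta|\ge|\delta|^2/4.$$
Thus (1) and (2) also hold for the block in stage 5, with context $c\lambda$. Its claim is the claim of the whole block. By induction, this claim is $\mathrm{val}(\nu'',c\lambda)=\mathrm{val}(\nu,c)$. ∎

## 3 The Networks

A **link of width $w$** between two nodes consists of $w$ paths with new interior nodes. The paths have $2L$ edges in a **long** link and two edges in a **short** link.

A **bundle** is a set of disjoint paths called **wires**. Each wire has $2r$ segments of $2L$ edges, separated by $2r-1$ **junctions**. For each $k$, a node called a **tap** is adjacent to the $k$th junction of every wire in the bundle.

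**Gadgets.** There are $P$ gadgets. Gadget $i$ has four **ports** $t_i^A,p_i^A,t_i^B,p_i^B$ and the following structure.

- It has a **narrow** bundle of $L$ wires, each with an $A$-end and a $B$-end. Every tap has a short link of width $1$ to $p_i^A$.
- For each side $X$, it has a **wide** bundle of $mL$ wires, each with a table end and a pointer end. Every tap has a short link of width $m$ to $p_i^X$.
- On side $X$, the table ends form a clique, the $X$-ends form a clique, and every $X$-end is adjacent to every pointer end.
- Short links of width $m$ join $t_i^X$ to every table end of side $X$, and $p_i^X$ to every $X$-end.

**Outer links.** For each side $X$ and all $i,j\in[P]$, add a **site** $s_{ij}^X$, a **hub** $h_j^X$ and a **gate** $g_j^X$. Add two **centers** $o^A,o^B$. Join them as follows.

| Link | Length | Width |
|---|---|---|
| $t_i^X$ to $s_{ij}^X$, and $p_i^X$ to $g_j^X$ | long | $M^2$ |
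| $t_i^X$ to $o^X$, and $p_i^X$ to $o^X$ | long | $m$ |
| $s_{ij}^X$ to $h_j^X$ (optional) | short | $m$ |
| $h_j^X$ to $g_j^X$ | short | $rm$ |
| $g_j^A$ to $g_j^B$ | short | $r$ |
| $o^A$ to $o^B$ | short | $P$ |

Two matrices $a,b\in\{0,1\}^{P\times P}$ specify which optional links are present. If $a_{ij}=0$, we delete the edges at $h_j^A$ from its link to $s_{ij}^A$, and keep the interior nodes. The matrix $b$ does the same on side $B$.

Every node is now within distance $10L$ of $o^A$. Attach two paths of length $10L$ to $o^A$, and attach further leaves to it until there are $n$ nodes. Call the result $G(a,b)$. Its nodes, its identifiers and its diameter $D=20L$ do not depend on $a$ and $b$.

Column $j$ is **common** for row $i$ if $a_{ij}=b_{ij}=1$. Such a column is a meeting place for gadget $i$. The family $\mathcal G$ consists of those $G(a,b)$ in which every row can be assigned a common column so that no column receives more than $r$ rows.

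**Parameters.** Given $n$ and $\epsilon$, take the largest $\ell$ with $K_\ell+2\le1/(4\epsilon)$. Then $M=(1/\epsilon)^{\Theta(1)}$. Before padding, the network has $M^{O(1)}$ nodes. For sufficiently small $c$ and sufficiently large $C$, it therefore fits into $n$ nodes, and
$$\log n\le M^{0.001},\qquad r\ge20\epsilon^{-c}.$$

## 4 Solving SSSP on a Known Topology

Fix $G\in\mathcal G$ and an assignment of rows to common columns, both known to all nodes. The source and the weights are arbitrary.

The **skeleton** is obtained by discarding pendant paths and replacing each link and wire segment by one edge. That edge gets the least weight of a path it replaces. Its endpoints learn this weight in $O(L)$ rounds.

A shortest path computation **with offsets** starts from a value $\phi(u)\in[0,\infty]$ at each vertex and computes $\min_u(\phi(u)+d(u,v))$ for every $v$. A source in $G$ gives finite offsets to at most two skeleton vertices. These offsets can be broadcast in $O(L)$ rounds.

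### 4.1 Shortest Paths Inside the Gadgets

Divide the skeleton edges of a gadget into four **pieces**. The table piece of side $X$ consists of the clique of table ends and its edges to $t_i^X$. The pointer piece of side $X$ contains the other edges of that side. The narrow bundle and its taps belong to the pointer piece of side $A$.

Ports $t_i^X$ and $p_i^X$ learn their pieces in $O(L)$ rounds. Each table end, $X$-end or wide tap reports $O(mL)$ weights over a link of width $m$, and each narrow tap reports $O(L)$ weights. Taps report the segments next to their junctions.

Let $j$ be the column assigned to row $i$. Over the links of width $M^2$, copy the table piece to $s_{ij}^X$ and the pointer piece to $g_j^X$. This takes $O(L)$ rounds. We call these four nodes the **players** of gadget $i$.

Call the narrow wire ends and the wide taps **special**. There are $O(L)$ special vertices. The two pointer pieces share only special vertices. Moreover, every path in a pointer piece between distinct table ends has a special interior vertex.

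Each player keeps distance estimates for its vertices, starting from the offsets, and always closes them under shortest paths in its own piece. The **key** of a vertex is the pair of its estimate and its identifier, ordered lexicographically. Its **true key** uses its true distance.

> **Algorithm `GadgetSSSP`**
>
> Set $\kappa:=-\infty$. Repeat until $\kappa=\infty$:
>
> 1. Each pointer player sends its table player the $m$ smallest finite keys above $\kappa$ among table ends.
> 2. Each table player updates its estimates and replies in the same way.
> 3. Each pointer player updates its estimates and sends the other pointer player its smallest finite key above $\kappa$ among special vertices.
> 4. The *cutoff* of a message is its largest key, or $\infty$ if it has fewer keys than requested. Set $\kappa$ to the least of the six cutoffs.

**Lemma 6.** *`GadgetSSSP` computes distances with offsets inside all gadgets simultaneously in $O(L)$ rounds.*

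*Proof.* We maintain the following invariant: a vertex of true key at most $\kappa$ has its exact distance at every player whose piece contains it.

Let $\kappa'$ be the new threshold, and let $v$ have a finite true key in $(\kappa,\kappa']$. Take a shortest path from an offset to $v$. Consider its suffix from the last vertex of true key at most $\kappa$, or the whole path if there is no such vertex. The distance of its first vertex is known to all players that hold that vertex.

Suppose the suffix has no special interior vertex. Then it stays on one side. It consists of a pointer part, a table part and a pointer part, some of which may be empty. The exact keys of the vertices where it changes pieces lie in $(\kappa,\kappa']$, so steps 1 and 2 transmit them. Hence $v$ receives its exact key. That key is also transmitted if $v$ is shared between pieces.

If the suffix had a special interior vertex, the same argument would give the first such vertex its exact key by step 3. This key lies strictly between $\kappa$ and $\kappa'$, contradicting the choice of $\kappa'$. So the invariant holds.

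If $\kappa'<\infty$, the message with the least cutoff lists one special vertex or $m$ table ends. Their true keys are at most $\kappa'$ and, by the invariant, exceed $\kappa$. There are $2mL$ table ends, so there are $O(L)$ iterations. A column serves at most $r$ gadgets, so its short links carry one iteration in $O(1)$ rounds. ∎

### 4.2 Algorithm for the Whole Network

We use the following facts [24, 27]. In an undirected graph with $p$ vertices and positive weights, the $k$ lightest edges at every vertex determine the $k$ nearest vertices of every vertex and their distances. Adding an edge of exact length from each vertex to each of its $k$ nearest vertices gives every connected pair a shortest path with $O(p/k)$ edges.

**Lemma 7.** *Suppose the centers hold two weighted undirected graphs that share $p=O(P)$ vertices. They can compute distances with offsets in the union in $O(\sqrt P)$ rounds.*

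*Proof.* Each center replaces its graph by the distances between the shared vertices, and propagates its offsets to them. Let $k=\lceil\sqrt p\rceil$. The centers exchange the $k$ lightest edges at every shared vertex and add the edges described above. They then run $O(p/k)$ Bellman–Ford iterations, exchanging $O(p)$ words in each. Their link has width $P$, so all this takes $O(\sqrt P)$ rounds. The remaining distances are computed locally. ∎

> **Algorithm `KnownTopologySSSP`**
>
> 1. Compute the skeleton weights and the source offsets. Send the pieces to their players.
> 2. Run `GadgetSSSP` once from each of the four ports, and once with the source offsets.
> 3. Replace each gadget by a clique on its ports, weighted by the distances from step 2. Give the ports the offsets from the fifth run, and keep any source offsets outside the gadgets. Gather this graph at the centers and apply Lemma 7.
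> 4. Run `GadgetSSSP` with the source offsets and the port distances from step 3.
> 5. Return the distances to the skeleton vertices and propagate them along the replaced and pendant paths. The source also propagates its own distance along its path.

**Lemma 8.** *Part (a) of Theorem 1 holds.*

*Proof.* The algorithm is correct because a gadget meets the rest of the network only at its ports.

For step 3, port $t_i^X$ reports the links at its $P$ sites. Port $p_i^X$ reports its links to the gates, the port distances, and the two short links at $g_i^X$. Each port sends $O(P)=O(mL)$ words to its center, over a link of width $m$. Center $o^B$ holds the links of side $B$, and $o^A$ holds everything else. They share $3P+1$ vertices. Results return along the same links. Since $\sqrt P\le L$, every step takes $O(L)=O(D)$ rounds. One more round turns exact distances into a tree.

To make the algorithm correct on all networks, every node first compares its identifier and its neighbors with those in $G$. On a mismatch it floods an alarm, for a number of rounds equal to the diameter of $G$. If some node hears no alarm, the network contains $G$ as a connected component, and so equals $G$. Hence all nodes agree on whether the network is $G$. If it is not, they run Bellman–Ford. ∎

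### 4.3 Part-wise Aggregation

**Lemma 9.** *Part (c) of Theorem 1 holds.*

*Proof.* In $O(L)$ rounds, aggregate along link paths, wire segments and pendant paths. This finishes the parts without a skeleton vertex, and moves every other value to a skeleton vertex of its part. Gather the names and values in each piece at its port, as in Section 4.1, counting each value once.

Parts are connected. So a part that meets a subgraph and is not contained in it includes a boundary vertex of that subgraph. It therefore suffices to forward:

- at most $mL+1$ partial aggregates from $t_i^X$ to $p_i^X$, through $o^X$;
- at most $L+2$ from $p_i^B$ to $p_i^A$, through the gates of column $i$;
- at most four from $p_i^A$ to $o^A$.

Send the names and values of sites, hubs and gates, and the part names of the ports, to the centers as in Lemma 8. Then $o^B$ forwards at most $3P+1$ partial aggregates to $o^A$. Return the results in reverse order.

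Every step takes $O(L)$ rounds, and no forwarding route depends on $a$ or $b$. ∎

## 5 The Lower Bound for Unknown Topologies

### 5.1 Hard Weights

Choose an independent, uniformly random instance $(\pi_i^A,Y_i^A,\pi_i^B,Y_i^B)$ for each gadget $i$. Embed its graph $H$ by a fixed injection: unindexed vertices become narrow wires, and indexed vertices become wide wires of their side. Table edges join table ends. Pointer edges of side $X$ join $X$-ends to pointer ends. All other edges of $H$ join $A$-ends.

The source is $o^A$. With $W=n^2$, assign the following weights.

- Weight $1$ goes to all wire edges, and to the edges of the links from $o^A$ to $p_i^A$ and from $p_i^A$ to the $A$-end of the start.
- Weight $W$ goes to the edges of $H$.
- Weight $(K+2)W$ goes to the **fallback** edge between the $A$-ends of the start and each sink.
- Weight $n^4$ goes to all other edges.

Only table ends initially know anything about the tables. Only narrow wire ends and pointer ends know anything about the pointers.

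By Lemma 5, the $A$-end of the answer's sink has distance at most $(K+1)W+n$. Every other sink has distance between $(K+2)W$ and $(K+2)W+n$, and a path to it that avoids its fallback edge has weight at least $(K+3)W$.

Since $\epsilon(K+2)\le1/4$, approximate distances identify the answer. So does an approximate tree, which contains exactly the fallback edges of the other sinks. Thus the outputs at the sinks of gadget $i$ define a **guess**, which equals the answer whenever the algorithm succeeds.

Fix an algorithm $\mathcal A$ and run it for $r$ **phases** of $L$ rounds each. All messages on one edge can be encoded in $S=LM^{0.003}$ bits. In Sections 5.2 and 5.3, the matrices $a,b$ are arbitrary.

### 5.2 What the Nodes Can Know

To **cut** a link is to select one edge from each of its paths. We select the edge at the hub of an optional link, at the port of a long link, and at the tap of a tap link. Define three kinds of edge sets.

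- $F_i^X$ cuts the present optional links of row $i$ on side $X$, the link from $t_i^X$ to $o^X$, and the tap links of the corresponding wide bundle. It has at most $2Pm$ edges.
- $F^X$ cuts, on side $X$, all hub–gate links, all links from $t_i^X$ to $o^X$, and all wide tap links. It has at most $4Prm$ edges.
- $F$ cuts all gate–gate links, the link between the centers, and all narrow tap links. It has at most $4Pr$ edges.

Let $\Pi_{i,\tau}^X$ be the messages across $F_i^X$ in the first $\tau$ phases. Below, the *inputs* include the matrices, the instances and the coins of $\mathcal A$.

**Lemma 10.**

1. *Each string $\Pi$ has a set of tables $\mathcal Y(\Pi)$, depending otherwise only on $i,X,\tau$, the coins and the matrix of side $X$, with this property. For any values of the inputs other than $Y_i^X$, the set of tables $Y_i^X$ giving $\Pi_{i,\tau}^X=\Pi$ is either empty or $\mathcal Y(\Pi)$.*
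2. *All $\Pi_{i,\tau}^X$ are determined by the messages across $F^X$, the coins, and the tables and matrix of side $X$.*
3. *The guess of gadget $i$ is determined by $\Pi_{i,r}^B$ and the inputs other than $Y_i^B$. If row $i$ has no common column, then $\Pi_{i,\tau}^A$ is determined by $\Pi_{i,\tau-1}^B$ and the inputs other than $Y_i^B$, and symmetrically with the sides exchanged.*
4. *Suppose Alice knows $a$, Bob knows $b$, and the instances and coins are public. With $4PrS$ bits of communication, Alice can learn all $\Pi_{i,\tau}^A$ and all guesses, and Bob can learn all $\Pi_{i,\tau}^B$.*

*Proof.* For any edge set $F'$, the state of a node after $k$ rounds is determined by the messages across $F'$ in those rounds and the inputs within distance $k$ of it in $G-F'$. This follows by induction on $k$. Here $k\le rL$, while crossing a bundle without its tap links takes $4rL$ edges.

(1) In $G-F_i^X$, the table ends, their port and its sites are connected to the rest of the network only through the wide bundle. Call an endpoint of an edge of $F_i^X$ *near* if it lies in this region or in the adjacent half of the bundle. Given the earlier messages across $F_i^X$, near endpoints depend on no instance data except $Y_i^X$, and the other endpoints do not depend on $Y_i^X$. Let $\mathcal Y(\Pi)$ consist of the tables for which the near endpoints, fed the messages in $\Pi$, send what $\Pi$ records.

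(2) Every message across $F_i^X$ either crosses $F^X$ or is sent on an optional link. In $G-F^X$, optional links of side $X$ are at distance at least $4rL$ from all pointers and from all data of the other side.

(3) In $G-F_i^B$, the sinks are at distance at least $4rL$ from the table ends holding $Y_i^B$. This proves the first assertion. The endpoints of $F_i^A$ are also at least that far from these table ends.

If row $i$ has no common column, every path in $G$ between endpoints of $F_i^A$ and $F_i^B$ contains all but at most two edges of a long link path or wire segment. Its length therefore exceeds $L$. So a message sent across $F_i^B$ in phase $\tau$ cannot affect $F_i^A$ in that phase.

(4) In $G-F$, the sides are connected only by narrow wires. Given the earlier messages across $F$, Alice can compute the states on side $A$ up to the middle of the narrow bundles, and Bob can compute the other states. They exchange the messages across $F$, round by round. ∎

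The next standard lemma describes what a transcript reveals about a table. Its proof is in Appendix A.

**Lemma 11.** *Every nonempty set of tables can be partitioned into classes, each with a set $\Phi$ of fixed cells, such that:*

1. *The tables of a class agree on $\Phi$. A uniform table of the class takes any prescribed values on $k\le2^\ell$ cells outside $\Phi$ with probability at most $2N^{-k}$.*
2. *For every $s$, the classes with $|\Phi|>2^\ell s$ together contain at most a $2^{-s}$ fraction of all possible tables.*

Fix one such partition for every set of tables. Let $\Phi_{i,\tau}^X$ be the fixed cells of the class containing $Y_i^X$ in the partition of $\mathcal Y(\Pi_{i,\tau}^X)$. For $\tau=0$, use a single class with no fixed cells. Define the set of **exposed entries** as
$$Q_{i,\tau}^X=\{e:(e,\pi_i^X(e))\in\Phi_{i,\tau}^X\}.$$
Row $i$ is **light** if $|Q_{i,\tau}^X|\le M^{0.85}$ for both sides and all $\tau\le r$.

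### 5.3 Light Rows Need a Common Column

**Lemma 12.** *For any $a,b$, with probability $1-o(1)$ all but $o(P)$ rows are light.*

*Proof.* Put $s_1=2PmS$ and $s_2=4PrmS$. There are at most $2^{s_1}$ strings $\Pi_{i,\tau}^X$. By Lemma 11(2) and a union bound over these strings,
$$\Pr\big[|\Phi_{i,\tau}^X|>2^{\ell+1}s_1\big]\le2^{-s_1}.$$
So with probability $1-o(1)$, none of these sets exceeds that size.

Fix $X$, $\tau$, the coins and the tables. By Lemma 10(2), the tuple $(\Phi_{i,\tau}^X)_i$ takes at most $2^{s_2}$ values as the pointers vary. Consider one fixed tuple that obeys the size bound. For uniform pointers, the number of entries whose pointed cell belongs to the tuple is a sum of independent indicators. Its mean is at most
$$\eta=2^{\ell+1}s_1P/m^2.$$
By a Chernoff bound, this number exceeds $6\eta+2s_2$ with probability at most $2^{-2s_2}$.

Take a union bound over the tuples, sides and phases. With probability $1-o(1)$,
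$$\sum_{i,X,\tau}|Q_{i,\tau}^X|\le2r(6\eta+2s_2)\le2rP\left(24M^{0.764}+8M^{0.784}\right)\le PM^{0.79}.$$
Hence at most $PM^{-0.06}$ rows are not light. ∎

**Lemma 13.** *If row $i$ has no common column, then the probability that it is light and its guess is correct is at most $2/N+o(1)$.*

*Proof.* We omit the subscript $i$. Call phase $\tau$ *bad for $A$* if $|Q_\tau^A|\le M^{0.85}$ and $Q_\tau^A$ contains the true entry of a leaf that has more than $0.9\ell$ predecessors with true entries outside $Q_{\tau-1}^B$. Define *bad for $B$* symmetrically.

Condition on all inputs other than $Y^B$, on $\Pi_{\tau-1}^B$, and on the class of $Y^B$. By Lemma 10(1), $Y^B$ is uniform in that class. The set $Q_{\tau-1}^B$ is now fixed, and by Lemma 10(3) so is $Q_\tau^A$.

First suppose that the unfixed cells of $Y^B$ were independent and uniform. The evaluation reads one new cell at each leaf. If the true entry of a leaf is outside $Q_{\tau-1}^B$, its value is uniform given the evaluation so far.

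Fix an entry $(\sigma,c)\in Q_\tau^A$ and a set $J$ of more than $0.9\ell$ predecessors of $\sigma$. The probability that all of them have true entries outside $Q_{\tau-1}^B$ and take the values listed in $c$ is at most $N^{-|J|}\le M^{-0.9}$.

The evaluation reads at most $2^\ell$ cells of $Y^B$. By Lemma 11(1), each of its outcomes is at most twice as likely under the actual distribution. So the phase is bad for $A$ with probability at most
$$2\cdot M^{0.85}\cdot2^\ell\cdot M^{-0.9}.$$
Summing over both sides and all phases, with probability $1-o(1)$ no phase is bad.

Suppose the row is light and no phase is bad. Let $\tau(\sigma)$ be the first phase in which the true entry of $\sigma$ is exposed on either side, or $\infty$ if there is none. These times satisfy the hypothesis of Lemma 4. Since $r<z^{0.05\ell}$, the true entry of the last leaf is never exposed.

Finally, condition on the inputs other than $Y^B$, on $\Pi_r^B$, and on the class of $Y^B$. This fixes the guess, by Lemma 10(3). By the same comparison with uniform cells, the probability that the true entry of the last leaf is outside $Q_r^B$ and its value equals the guess is at most $2/N$. ∎

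### 5.4 Reduction from Set Intersection

Let $\mathcal D$ be the following distribution on $(a,b)$. Independently for each row, choose a uniform **planted** column and set both bits there to $1$. At every other position, choose a uniform side, give that side a uniform **free bit**, and give the other side a $0$.

The next lemma is proved in Appendix B.

**Lemma 14.** *Suppose a two-party public-coin protocol on inputs $a,b$ announces a set $I\subseteq[P]$. Suppose that $\Pr[i\in I]\le1/10$ on every input where row $i$ has no common column, and that $\mathbb E|I|\ge P/2$ under $\mathcal D$. Then the protocol communicates $\Omega(P^2)$ bits.*

*Proof of Theorem 1.* Parts (a) and (c) are Lemmas 8 and 9. For part (b), suppose that $T_{\mathcal A}(G)\le rL$ for every $G\in\mathcal G$.

Alice and Bob draw the instances and the coins publicly, and simulate $\mathcal A$ on $G(a,b)$ by Lemma 10(4). Each of them can then compute the exposed entries of their own side. Both know the answers. With $O(P)$ further bits, they announce the set $I$ of rows that are light and have a correct guess.

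By Lemma 13, a row without a common column belongs to $I$ with probability at most $1/10$.

Under $\mathcal D$, the probability that some column is planted more than $r$ times is at most $P/r!=o(1)$. So $G(a,b)\in\mathcal G$ with probability $1-o(1)$, and all guesses are correct with probability at least $2/3-o(1)$. With Lemma 12, this gives $\mathbb E|I|\ge P/2$.

The protocol communicates
$$4PrS+O(P)=O\big(PM^{0.514}\big)=o(P^2)$$
bits, contradicting Lemma 14. Hence some $G\in\mathcal G$ has
$$T_{\mathcal A}(G)>rL=rD/20\ge D\epsilon^{-c}.\qquad∎$$

## 6 Conclusion and Future Work

No single CONGEST algorithm for exact SSSP comes within a subpolynomial factor of the best algorithm on every network. For small $\epsilon$, approximation algorithms must lose a power of $1/\epsilon$ as well. The obstacle is an intersection problem hidden in the topology, which part-wise aggregation does not solve.

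Three questions remain. First, the best competitive exponent for exact SSSP is unknown, and ours is presumably far from it. Second, our theorem says nothing about constant $\epsilon$ or minimum spanning trees, where polylogarithmic competitiveness on unknown networks may still be possible. Third, we do not know which graph parameter describes the complexity of exact SSSP when the topology is known.

# Appendices

## A Dense Partitions

*Proof of Lemma 11.* Let $\mathcal Y'$ be the set of tables not yet assigned to a class. Choose a maximal set of cells $\Phi$ for which some assignment $y$ satisfies
$$\Pr_{Y\in\mathcal Y'}[Y_\Phi=y]\ge2^{|\Phi|/2^\ell}N^{-|\Phi|}.$$
Such a set exists, because the empty set qualifies. Make $\{Y\in\mathcal Y':Y_\Phi=y\}$ a class, remove it, and repeat.

By maximality, any assignment to $k$ further cells has probability at most $2^{k/2^\ell}N^{-k}$ within the class. This proves (1).

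The class contains at most an $N^{-|\Phi|}$ fraction of all possible tables. So $\mathcal Y'$ contains at most a $2^{-|\Phi|/2^\ell}$ fraction of them. Apply this to the first class with $|\Phi|>2^\ell s$. That class and all later ones lie in the current $\mathcal Y'$, which proves (2). ∎

## B Certifying Many Intersections

Two-party simulation across a small cut is the usual route to CONGEST lower bounds; see, for example, [1]. Here the two-party problem is to certify that many rows intersect.

Let $\mathsf h$ denote Hellinger distance. We use the chain rule for mutual information [10] and four facts from [5].

- Total variation distance is at most $\sqrt2\,\mathsf h$.
- If $Z$ is a uniform bit, then $I(Z;\Pi)$ is at least the squared Hellinger distance between the distributions of $\Pi$ given $Z=0$ and given $Z=1$.
- *Cut-and-paste:* the transcript distributions of a private-coin protocol satisfy $\mathsf h(\Pi(x,y),\Pi(x',y'))=\mathsf h(\Pi(x,y'),\Pi(x',y))$.
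- *Pythagorean property:* they also satisfy $\mathsf h^2(\Pi(x,y),\Pi(x',y))\le2\,\mathsf h^2(\Pi(x,y),\Pi(x',y'))$.

*Proof of Lemma 14.* Suppose the protocol communicates at most $\delta P(P-1)$ bits. Condition on the public coins, the planted columns and the chosen sides. The $P(P-1)$ free bits are then independent. So their average mutual information with the transcript is at most $\delta$.

Choose a uniform row $i$ and a uniform ordered pair of distinct columns $j,k$. Fix the public coins, the planted columns of the other rows, and the chosen sides outside positions $(i,j)$ and $(i,k)$. Treat all other positions of row $i$ as unplanted.

The players can now sample all bits outside these two positions privately. This gives a private-coin protocol on $x=a_{ij}a_{ik}$ and $y=b_{ij}b_{ik}$, with transcript distribution $\Pi(x,y)$. Write $\approx$ when the squared Hellinger distance is $O(\delta)$ on average over the choices just made.

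When $j$ is planted, position $(i,k)$ holds a free bit of either side with equal probability. The information bound therefore gives
$$\Pi(10,10)\approx\Pi(11,10)\qquad\text{and}\qquad\Pi(10,10)\approx\Pi(10,11).$$
Hence $\Pi(11,10)\approx\Pi(10,11)$, and cut-and-paste gives $\Pi(11,11)\approx\Pi(10,10)$. Exchanging $j$ and $k$ gives $\Pi(11,11)\approx\Pi(01,01)$. Thus $\Pi(10,10)\approx\Pi(01,01)$, and the Pythagorean property gives
$$\Pi(10,10)\approx\Pi(01,10).$$

On input $(01,10)$, row $i$ has no common column, so it is announced with probability at most $1/10$. Under $\mathcal D$ with $j$ planted, the input is $(10,10)$, $(11,10)$ or $(10,11)$. Therefore
$$\tfrac12\le\mathbb E|I|/P\le\tfrac1{10}+O(\sqrt\delta),$$
and so $\delta=\Omega(1)$. ∎
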